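\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Wo}{W^{1,p}_0}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title[Uncountably many eigenvalues of the $p$-Laplacian]
{A domain with uncountably many eigenvalues of the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For $n\geq 3$ and $1<p\leq n$, $p\neq 2$, we construct a bounded domain
in $\RR^n$, smooth except at one boundary point, on which the Dirichlet
spectrum of the $p$-Laplacian contains a Cantor set.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
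\section{Introduction and statement of results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The $p$-Laplacian, $1<p<\infty$, is the operator
$\Delta_p u=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$. A real number
$\lambda$ is a Dirichlet eigenvalue on a bounded open set
$\Omega\subset\RR^n$ if the equation
$$
-\Delta_p u=\lambda |u|^{p-2}u
$$
has a non-zero weak solution $u\in\Wo(\Omega)$. We write $\spec_p(\Omega)$
for the set of eigenvalues. For $p=2$, and on an interval for every $p$,
this set is a sequence tending to infinity.

In the remaining cases much less is known. On a domain the first
eigenvalue $\lambda_1(\Omega)$ is simple and isolated
\cite{anane,lindqvist90}, and the second has a variational description
\cite{anane_tsouli}. Minimax methods produce an unbounded sequence of
eigenvalues \cite{garcia_peral}. The following question about the
spectrum as a whole is of long standing, see for example the survey
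\cite{lindqvist08}.

\begin{question}\label{question}
Is the Dirichlet spectrum of the $p$-Laplacian on a bounded domain always
discrete? Is it at least countable?
\end{question}

The closest earlier results are of two kinds. Some show that the minimax
sequence can miss eigenvalues. Binding and Rynne
\cite{binding_rynne07,binding_rynne08} proved this for the periodic
problem with a potential, where they obtain any finite number of extra
eigenvalues. A recent preprint of Bobkov \cite{bobkov} proves it for the
Dirichlet problem on certain rectangles when $p$ is close to $2$. In
another direction, Brasco and Franzina \cite{brasco_franzina} found a
non-discrete spectrum for a different problem, in which the gradient and
the function are measured with different exponents, on an open set with
infinitely many components. We know of no earlier example in which
$\spec_p(\Omega)$ fails to be discrete.

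We answer both parts of Question \ref{question} in the negative.

\begin{thm}\label{main}
Let $n\geq 3$ and $1<p\leq n$, $p\neq 2$. There is a bounded connected
open set $\Omega\subset\RR^n$, whose boundary is smooth away from one
point, such that $\spec_p(\Omega)$ contains a Cantor set.
\end{thm}

Thus there is a counterexample for every $p\neq 2$, and on these domains
no countable family of minimax principles can give all eigenvalues.

The plan of the proof comes from the work of Dahl \cite{dahl} on
prescribing Dirac eigenvalues. There each eigenvalue is supplied by a
small building block, and the blocks are attached by a surgery which
hardly moves the rest of the spectrum \cite{baer_dahl}. Our blocks are too
small to carry low eigenvalues of their own. Instead, for suitable
boundary values, each has two stable states of different energy. We join
a block to the domain by thin tubes and arrange that a chosen
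eigenfunction delivers these boundary values. The eigenvalue then splits
in two. The surgery takes place in an arbitrarily small ball, so it can be
repeated until every eigenvalue obtained has been split infinitely often.
Dahl uses a degree argument to control the errors of the surgery. Here the
eigenvalues persist because they come from local minima, as in Kohn and
Sternberg \cite{kohn_sternberg}.

Some further ingredients are borrowed. The two stable states are adapted
from the examples of non-uniqueness for
$-\Delta_p u=\lambda|u|^{p-2}u+f$ in \cite{delpino} for $p>2$ and in
\cite{fleckinger} for $p<2$. Replacing a potential by small holes is the
method of Cioranescu and Murat \cite{cioranescu_murat}, see
\cite{ansini_braides} for general $p$. Infinitely many small attachments
were used by Hempel, Seco and Simon \cite{hempel} to prescribe the
essential spectrum of the Neumann Laplacian.

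%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix $n$ and $p$ as in Theorem \ref{main}. We write
$\Phi(\xi)=|\xi|^{p-2}\xi$ for numbers and for vectors, $\|\cdot\|$ for
the $L^p$-norm, and $B_r$ for the open ball of radius $r$ about the
origin. For a set $Y$ we put $\pm Y=Y\cup(-Y)$, and we call $Y$ symmetric
if $Y=-Y$. Functions in $\Wo$ are extended by zero. The letter $c$ denotes
positive constants.

We use three standard facts.
\begin{itemize}
\item[(R1)] If $u\geq 0$ and $-\Delta_p u\leq Lu^{p-1}$ in a ball of
radius at most $1$, then the supremum of $u$ on the concentric ball of
half the radius is at most $c(n,p,L)$ times the $L^p$-average of $u$ on
the whole ball \cite{serrin}.
\item[(R2)] If $u$ and $\Delta_p u$ are bounded, then $u$ satisfies local
$C^{1,\alpha}$-estimates in the interior and up to any smooth part of the
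boundary on which it vanishes \cite{dibenedetto,lieberman}.
\item[(R3)] If $u\geq 0$ is $C^1$ and $\Delta_p u\leq Lu^{p-1}$ in a
connected open set, then $u\equiv 0$ or $u>0$. In the second case the
inner normal derivative is positive at each smooth boundary point where
$u$ is $C^1$ and vanishes \cite{vazquez}.
\end{itemize}

A \emph{configuration} is a pair $(\Omega,\mu)$. Here
$\Omega\subset B_3\setminus\{0\}$ is open and symmetric, and
$\mu=V\,dx+k\,dS$ is an even measure, where $V\geq 0$ is a bounded
function and $k\geq 0$ is a bounded function on a compact smooth
hypersurface. The \emph{energy} of an odd function $v\in L^p(B_3)$ is
$$
E(v)=\int|\nabla v|^p\,dx+\int|v|^p\,d\mu
$$
if $v\in\Wo(\Omega)$, and $E(v)=\infty$ otherwise. Let $X$ be the set of
odd functions with $\|v\|=1$, with the $L^p$-topology. The sublevel sets
of $E$ in $X$ are compact.

An open set $U\subset X$ is a \emph{well} if
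$$
m(U):=\inf_U E<\inf_{\partial U}E .
$$
The infimum $m(U)$ is then attained on a compact subset of $U$, whose
elements we call the minimizers of $U$. A minimizer satisfies
\begin{equation}\label{euler}
\int\Phi(\nabla v)\cdot\nabla\phi\,dx+\int\Phi(v)\phi\,d\mu
=\lambda\int\Phi(v)\phi\,dx
\end{equation}
with $\lambda=m(U)$ for all odd $\phi\in\Wo(\Omega)$. For even $\phi$ both
sides vanish, so (\ref{euler}) holds for all $\phi\in\Wo(\Omega)$. In
particular $m(U)\in\spec_p(\Omega)$ if $\mu=0$.

Let $\psi\geq 0$ be smooth and insert $\phi=\psi\min(jv^+,1)$ in
(\ref{euler}). Letting $j\to\infty$ shows that
$-\Delta_p v^+\leq|\lambda|(v^+)^{p-1}$ across the boundary of $\Omega$ and
across the hypersurface. The same holds for $v^-$. This argument is local,
so (R1) applies to $v^\pm$ wherever (\ref{euler}) holds.

Let $B^+$ be the open unit ball with centre $e_n$, let $B^-=-B^+$, and put
$\Omega_0=B^+\cup B^-$. The two balls touch at the origin. A symmetric
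open set $\Omega\subset B_3$ is \emph{admissible} if it agrees with
$\Omega_0$ near the origin and has smooth boundary elsewhere. If a
configuration agrees with $(\Omega_0,0)$ near the origin, then by (R1) and
(R2) the restriction of a minimizer $v$ to $\overline{B^+}$ is $C^1$ near
$0$. We call a well \emph{positive} if this restriction satisfies
$\partial_n v(0)>0$ for each of its minimizers.

For energies of configurations we write $E_j\to E$ for
$\Gamma$-convergence on the odd functions in $L^p$. This means that
$\liminf E_j(v_j)\geq E(v)$ whenever $v_j\to v$, and that every $v$ is the
limit of a sequence with $E_j(v_j)\to E(v)$.

\begin{lemma}\label{stability}
Suppose that $E_j\to E$ and that $U$ is a well for $E$. Then
$\liminf_j\inf_{\partial U}E_j>m(U)$ and $\inf_U E_j\to m(U)$, so $U$ is a
well for $E_j$ when $j$ is large. Every sequence $v_j\in\overline U$ with
$\limsup E_j(v_j)\leq m(U)$ has a subsequence converging to a minimizer
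of $U$.

If the $v_j$ are minimizers of wells for $E_j$, and all the configurations
agree with $(\Omega_0,0)$ in an open set $O$, then this subsequence
converges in $C^1$ on compact subsets of $\overline{B^+}\cap O$. In
particular, if $0\in O$ then positive wells remain positive for large $j$.
\end{lemma}

\begin{proof}
Sequences of bounded energy are precompact in $L^p$. Hence
$\liminf_j\inf_F E_j\geq\inf_F E$ for closed $F\subset X$. Normalizing a
recovery sequence for a minimizer gives $\limsup_j\inf_U E_j\leq m(U)$.
This proves the first part. The second follows from (R1) and (R2).
\end{proof}

\begin{lemma}\label{small}
If $(\Omega_j,\mu_j)$ agrees with $(\Omega,0)$ outside $B_{s_j}$ and
$s_j\to 0$, then the energies converge.
\end{lemma}

\begin{proof}
Let $v$ be the limit of a sequence of bounded energy. Then
$\chi v\in\Wo(\Omega)$ for every smooth $\chi$ vanishing near $0$. Since
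$p\leq n$ a point has zero $p$-capacity, so $v\in\Wo(\Omega)$. The lower
bound now follows from weak lower semicontinuity. The upper bound holds
because $E_j(v)=E(v)$ for odd $v\in C_c^\infty(\Omega)$ and large $j$, and
such functions are dense.
\end{proof}

The measure $\mu$ is only a tool, and the next lemma removes it.

\begin{lemma}\label{holes}
Let $\Omega$ be admissible, and let $(\Omega',\mu)$ agree with
$(\Omega,0)$ outside a compact subset of $B_s\setminus\{0\}$. Suppose
finitely many positive wells for $(\Omega',\mu)$ are given. Then there is
an admissible set $\widetilde\Omega$, equal to $\Omega$ outside $B_s$,
such that they are positive wells for $(\widetilde\Omega,0)$, with values
$m$ as close as we wish to the given ones.
\end{lemma}

\begin{proof}
We make three successive approximations, each within a compact subset of
$B_s\setminus\{0\}$. By Lemma \ref{stability} it is enough to check that
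the energies converge each time.

First we mollify $\mu$ with an even kernel. If $v_j\rightharpoonup v$ in
$W^{1,p}$ and $y_j\to0$, then
$\int|v_j(x+y_j)|^p\,d\mu(x)\to\int|v|^p\,d\mu$, by compactness of the
embedding and of the trace. So the energies converge, and we may assume
that $\mu=V\,dx$ with $V\in C_c^\infty(B_s\setminus\{0\})$.

Next we replace $V$ by holes. The $p$-capacity of $\overline{B_a}$ in
$B_b$ is
$$
\capa(a,b)=|S^{n-1}|\Big(\int_a^b\tau^{-\frac{n-1}{p-1}}\,d\tau\Big)^{1-p},
$$
which takes every positive value as $a$ runs through $(0,b)$. Let
$\bar v(\tau)$ be the mean of $v$ over the sphere of radius $\tau$. The
inequalities of Jensen and H\"older give
\begin{equation}\label{means}
\int_{B_b\setminus B_a}|\nabla v|^p\geq
\capa(a,b)\,|\bar v(b)-\bar v(a)|^p .
\end{equation}
Divide $\RR^n$ into cubes $Q$ of side $\rho$ with centres
$x_Q\in\rho\ZZ^n$. Let $\theta=\theta(\rho)$ tend to $0$ so slowly that
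$\rho^p/\capa(\theta,1/2)\to0$ as $\rho\to0$. Whenever $V(x_Q)>0$, remove
from $\Omega'$ the closed ball about $x_Q$ of radius $a_Q$, where
$\capa(a_Q,\theta\rho)=V(x_Q)\rho^n$. Call the result $\Omega'_\rho$. The
union $Y_\rho$ of the concentric balls of radius $\theta\rho$ has measure
tending to $0$.

Suppose that $v_\rho\in\Wo(\Omega'_\rho)$ converges weakly to $v$. The
lower limit of the integrals of $|\nabla v_\rho|^p$ outside $Y_\rho$ is at
least $\int|\nabla v|^p$. By (\ref{means}) the integral over $Y_\rho$ is
at least $\sum_Q V(x_Q)\rho^n|\bar v_Q|^p$, where $\bar v_Q$ is the mean
of $v_\rho$ over the sphere of radius $\theta\rho$ about $x_Q$. Using
(\ref{means}) between the radii $\theta\rho$ and $\rho/2$, and then the
trace and Poincar\'e inequalities, we get
$$
\int_Q|v_\rho-\bar v_Q|^p\leq
c\rho^p\Big(1+\frac1{\capa(\theta,1/2)}\Big)\int_Q|\nabla v_\rho|^p .
$$
So the sum tends to $\int V|v|^p$, which proves the lower bound. For the
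upper bound let $w_\rho$ be $0$ on the holes, $1$ outside $Y_\rho$, and
$p$-harmonic in between. For odd $v\in C_c^\infty(\Omega')$ we have
$w_\rho v\to v$ and
$\int|\nabla(w_\rho v)|^p\to\int|\nabla v|^p+\int V|v|^p$. Thus we may
assume that $\mu=0$.

Finally we smooth the boundary. By a partition of unity write
$\Omega'=\{f>0\}$, where $f$ is smooth and even on $\RR^n\setminus\{0\}$
and $df\neq0$ at all its zeros outside a compact set
$Y\subset B_s\setminus\{0\}$. Take an even function $\chi\geq0$ in
$C_c^\infty(B_s\setminus\{0\})$ which is positive on $Y$. If $\tau>0$ is a
regular value of $f/\chi$ on $\{\chi>0\}$, then $\{f>\tau\chi\}$ is
admissible. As $\tau\downarrow0$ these sets increase to $\Omega'$, so the
energies converge.
\end{proof}

We also need a way of making minimizers unique.

\begin{lemma}\label{generic}
Let $O$ be a bounded open set, and let $F$ be a functional on a set of
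functions in $L^p(O)$, or on a set of functions with restrictions in
$L^p(O)$. Suppose that
$$
M(V)=\inf_v\Big(F(v)+\int_O V|v|^p\Big)
$$
is finite for $V$ in an open convex subset of $C(\overline O)$. Then for a
dense set of such $V$, all minimizers have the same absolute value on $O$.
\end{lemma}

\begin{proof}
The function $M$ is concave and monotone, hence continuous. By Mazur's
theorem \cite[Thm.~1.20]{phelps}, a continuous concave function on an open
convex subset of a separable Banach space is G\^ateaux differentiable on a
dense set. If $v$ is a minimizer for $V$, then
$M(V+W)\leq M(V)+\int_O W|v|^p$. So at a point of differentiability the
derivative is $W\mapsto\int_O W|v|^p$, and this determines $|v|$ on $O$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Building blocks with two stable states}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

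A \emph{block} consists of a smooth domain $C$ whose closure is
diffeomorphic to a closed ball, a function $g\in C^1(\overline C)$, a
function $b\in L^\infty(C)$ with $\sup|b|<\lambda_1(C)$, a closed ball
$K\subset C$, and a real number $t$. For $z\in W^{1,p}(C)$ we put
$$
G(z)=\int_C\big(|\nabla z|^p-b|z|^p\big),\qquad \ell(z)=\int_K z .
$$
On $g+\Wo(C)$ the functional $G$ is weakly lower semicontinuous and
satisfies $G(z)\geq c^{-1}\|z\|_{W^{1,p}}^p-c$. Infima of $G$ will always
be taken within $g+\Wo(C)$.

This section is the only place where we use $p\neq2$. Its aim is the
following statement.

\begin{prop}\label{block}
Given an open ball and a number $\kappa>0$, there are a block with
$\overline C$ in this ball and $|b|\leq\kappa$, and a number $\delta>0$,
with the following property. Suppose that $z\in W^{1,p}(C)$ satisfies
$|z-g|\leq\delta$ on $\partial C$ and $\ell(z)\leq t$. Then there is
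$z'\in z+\Wo(C)$ with
\begin{equation}\label{gain}
\|z'\|\leq 1/\delta,\qquad G(z')\leq G(z)-\delta\,(1+\|z\|^p).
\end{equation}
If $\ell(z)=t$, we can require in addition that $\ell(z')\leq t-\delta$.
\end{prop}

For $p<2$ we need a $p$-harmonic function with a zero of high order.
Separable solutions of the following kind go back to Krol' \cite{krol}.

\begin{lemma}\label{zonal}
Let $p<2$. There are arbitrarily large real numbers $N$ for which there is
a $p$-harmonic function $h\in C^1(\RR^n)$, positively homogeneous of
degree $N$, with $\nabla h\neq0$ away from the origin.
\end{lemma}

\begin{proof}
We look for $h=|x|^Nf(\theta)$, where $\theta$ is the angle from $e_1$.
Write $Nf=W\cos\phi$ and $f'=-W\sin\phi$, so that
$|\nabla h|=|x|^{N-1}W$. With $\beta=N(p-1)+n-p$ the equation
$\Delta_ph=0$ reads
$$
(\sin^{n-2}\theta\;W^{p-2}f')'+N\beta\sin^{n-2}\theta\;W^{p-2}f=0 .
$$
For $W>0$ this is equivalent to
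$$
\phi'=N+J\cos\phi,\quad \frac{W'}{W}=J\sin\phi,\quad
J=\frac{(\beta-N)\cos\phi-(n-2)\cot\theta\sin\phi}
{(p-1)\sin^2\phi+\cos^2\phi}.
$$
The planar system $\dot\theta=\theta$, $\dot\phi=\theta(N+J\cos\phi)$ is
smooth near the origin, where it has a saddle with eigenvalues $1$ and
$2-n$. Its unstable manifold is the graph of a solution with $\phi(0)=0$
and $\phi'(0)=\beta/(n-1)>0$. This solution extends to $[0,\pi/2]$ and
depends continuously on $N$. It is positive for $\theta>0$, since
$\phi'=\beta$ wherever $\phi=0$. On $[\pi/4,\pi/2]$ we have
$\phi'\geq N(p-1)-(n-2)$ for large $N$. Hence $\phi(\pi/2)\to\infty$ as
$N\to\infty$, and $\phi(\pi/2)\in\pi\ZZ$ for arbitrarily large $N$.

For such $N$ the function $J$ is bounded, so there is a positive solution
$W$ on $[0,\pi/2]$. We have $f'(0)=f'(\pi/2)=0$, and we extend $f$ by
$f(\pi-\theta)=f(\theta)$. Then $h$ is $C^1$. The continuous vector field
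$\Phi(\nabla h)$ is divergence free away from a line and a hyperplane, and
therefore weakly divergence free.
\end{proof}

\begin{lemma}\label{twosides}
For every $\kappa>0$ there is a block with $\overline C\subset B_3$ and
$|b|\leq\kappa$ such that both $\inf_{\ell<t}G$ and $\inf_{\ell>t}G$ are
smaller than $\inf_{\ell=t}G$.
\end{lemma}

\begin{proof}
We may assume $\kappa<\lambda_1(B_3)$. For numbers and for vectors put
$$
R(\xi,\eta)=|\xi+\eta|^p-|\xi|^p-p\,\Phi(\xi)\cdot\eta\geq0 .
$$

First suppose $p<2$. Then
$$
\tfrac12|\xi+\eta|^p-c|\xi|^p\leq R(\xi,\eta)\leq|\xi|^{p-2}|\eta|^2 .
$$
Take $h$ from Lemma \ref{zonal} with $N>1+n/(2-p)$, and choose $a$ with
$n/(2-p)<a<N-1$. Let $C=B_1$, $g=h$, $K=\overline{B_r}$,
$b=\kappa 1_K$ and $t=0$, where $r$ is small. Put $H=\int_C|\nabla h|^p$.
Since $h$ is $p$-harmonic, every $z\in h+\Wo(C)$ satisfies
$$
G(z)=H+\int_CR(\nabla h,\nabla z-\nabla h)-\kappa\int_K|z|^p .
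$$
If $\ell(z)=0$, the Poincar\'e inequality on $K$ gives
$\kappa\int_K|z|^p\leq\frac12\int_K|\nabla z|^p$ for small $r$. Hence
$$
\inf_{\ell=0}G\geq H-c\int_K|\nabla h|^p\geq H-c\,r^{n+p(N-1)} .
$$
Fix $\psi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and let
$z_\pm=h\pm r^a\psi$. For small $r$ we have $\pm z_\pm\geq r^a/2$ on $K$,
so $\pm\ell(z_\pm)>0$. As $\nabla h\neq0$ on the support of $\nabla\psi$,
$$
G(z_\pm)\leq H+c\,r^{2a}-c^{-1}r^{n+pa}.
$$
The exponent $n+pa$ is smaller than both $2a$ and $n+p(N-1)$. This proves
the lemma for $p<2$.

Now suppose $2<p\leq n$. Then $R(\xi,\eta)$ is bounded above and below by
constant multiples of $|\xi|^{p-2}|\eta|^2+|\eta|^p$. Let
$A=\{1<|x|<2\}$, and let $y$ be the radial function on
$\RR^n\setminus\{0\}$ which vanishes for $|x|\geq2$ and satisfies
$$
y'\geq0,\qquad r^{n-1}y'(r)^{p-1}=\int_r^\infty1_{(1,2)}(\tau)\,
\tau^{n-1}\,d\tau .
$$
Then $-\Delta_py=1_A$, and $y\to-\infty$ at the origin because $p\leq n$.
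For small $\theta>0$ put
$$
g=1+\theta y,\qquad b=\theta^{p-1}g^{1-p}1_A .
$$
We have $1/2\leq g\leq1$ on $A$, $0\leq b\leq\kappa$, and
$-\Delta_pg=b\,\Phi(g)$. Let $K$ be a closed ball in $\{1<|x|<3/2\}$
disjoint from the ray $\Lambda=[0,\infty)e_1$, and let $t=\ell(g)$. For
any smooth domain $C$ with $K\subset C$ and
$\overline C\subset B_3\setminus\Lambda$, and any $w\in\Wo(C)$,
\begin{equation}\label{expansion}
G(g+w)-G(g)=\int R(\nabla g,\nabla w)-\int_A b\,R(g,w).
\end{equation}

If $\ell(w)=0$, then
$$
\int_A|w|^p\leq c\int_A|\nabla w|^p,\qquad
\int_Aw^2\leq c\int_A|\nabla y|^{p-2}|\nabla w|^2 .
$$
The first is the Poincar\'e inequality. For the second, use the Poincar\'e
inequality on $\{1<|x|<3/2\}$ and then integrate along radii with the
Cauchy--Schwarz inequality. This is possible since $y'$ is comparable to
$(2-r)^{1/(p-1)}$ on $(1,2)$, so that $\int_1^2(y')^{2-p}\,dr<\infty$. It
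follows that the last term in (\ref{expansion}) is at most
$c\,\theta\int_AR(\nabla g,\nabla w)$, with $c$ independent of $\theta$
and $C$. We fix $\theta$ with $c\,\theta\leq1$ and obtain
$\inf_{\ell=t}G=G(g)$.

It remains to choose $C$. Let $\psi=\psi_1\psi_2\psi_3$, where the factors
take values in $[0,1]$ and are chosen as follows. The function
$\psi_1\in C_c^\infty(B_3)$ equals $1$ on $B_2$, so its gradient is
supported where $\nabla y=0$. Next $\psi_2=\max(0,1+y/M)$ with $M$ large.
It vanishes near the origin, and the formula for $y'$ gives
$\int|\nabla y|^{p-2}|\nabla\psi_2|^2\leq|A|/M$. Finally $\psi_3$ is
smooth, vanishes near $\Lambda$, and is close to $1$ in $W^{1,2}(B_3)$.
Such a function exists because $n\geq3$. Since $\nabla y$ is bounded on
the support of $\psi_2$, we can make
$\int|\nabla g|^{p-2}|\nabla\psi|^2$ arbitrarily small while keeping
$\int_A\psi^2\geq|A|/2$ and $\ell(\psi)>0$.

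The set $B_3\setminus\Lambda$ is star-shaped about $-e_1$. We take for $C$
a smooth star-shaped domain, relatively compact in this set, which
contains $K$ and the support of $\psi$. By (\ref{expansion}),
$$
G(g+\sigma\psi)-G(g)\leq-c^{-1}\sigma^2+c\,|\sigma|^p ,
$$
which is negative for small $\sigma\neq0$ of either sign.
\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Scaling a block by a factor $\rho$ multiplies $b$ by $\rho^{-p}$. So
Lemma \ref{twosides} provides a block in the given ball with
$|b|\leq\kappa/2$. By coercivity its strict inequalities survive uniformly
small changes of $b$. By Lemma \ref{generic} we can make such a change so
that all global minimizers of $G$ have the same absolute value.

The global minimizer is then unique. Indeed, let $z_1,z_2$ be minimizers
and put $w=(z_1-z_2)/2\in\Wo(C)$. At almost every point $w=0$ or $w=z_1$.
Testing the equation for $z_1$ with $w$ therefore gives
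$\int|\nabla w|^p=\int b|w|^p$, and so $w=0$. After replacing $(g,t)$ by
$(-g,-t)$ if necessary, we have
\begin{equation}\label{threelevels}
\inf G<\inf_{\ell\leq t}G<\inf_{\ell=t}G .
\end{equation}

We first prove the statement for $\ell(z)=t$. Let $\zeta$ minimize $G$ on
$\{\ell\leq t\}$, so that $\ell(\zeta)<t$. Given $z$ with
$|z-g|\leq\delta$ on $\partial C$, put
$$
z'=\max\big(\zeta-\delta,\min(z,\zeta+\delta)\big),\qquad
\zeta'=\zeta+z-z' .
$$
Then $z'\in z+\Wo(C)$ and $\zeta'\in g+\Wo(C)$, and
$|z'-\zeta|=|\zeta'-z|\leq\delta$. For small $\delta$ it follows that
$\|z'\|\leq1/\delta$ and $\ell(z')\leq t-\delta$. At almost every point
the pair $(\nabla z',\nabla\zeta')$ is a permutation of
$(\nabla z,\nabla\zeta)$. Hence
$$
G(z)-G(z')\geq G(\zeta')-G(\zeta)-c\,\delta\,(1+\|\zeta'\|^p).
$$
Suppose that (\ref{gain}) fails for a sequence $\delta_j\to0$ and
functions $z_j$. Then
$G(\zeta_j')\leq G(\zeta)+c\,\delta_j(1+\|\zeta_j'\|^p)$. By coercivity
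the $\zeta'_j$ have a weak limit point in $g+\Wo(C)$. It satisfies
$\ell=t$ and $G\leq G(\zeta)$, contrary to (\ref{threelevels}).

For $\ell(z)\leq t$ the argument is the same, with $\zeta$ the global
minimizer.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Splitting an eigenvalue}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now attach one block and obtain one new well.

\begin{prop}\label{surgery}
Let $\Omega$ be admissible, let $U_1,\dots,U_j$ be positive wells for
$(\Omega,0)$, and let $U$ be one of them. Let $s,\eta>0$. There are an
admissible set $\widetilde\Omega$, equal to $\Omega$ outside $B_s$, and an
open set $U'\subset X$, such that $U_1,\dots,U_j,U'$ are positive wells
for $(\widetilde\Omega,0)$ and their values there satisfy
$$
0<m(U')-m(U)<\eta .
$$
\end{prop}

The boundary values $g$ will be passed to the block through a strongly
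absorbing wall. The next lemma says that the strength of the wall
determines the values which get through.

\begin{lemma}\label{wall}
Let $C$ be a smooth bounded domain, $g\in C(\partial C)$, $\gamma>0$, and
$\omega=\{x\in\partial C:|g(x)|>\gamma\}$. Let $O$ be a neighbourhood of
$\overline\omega$. Let $v_0$ be zero on $O\cap\overline C$ and $C^1$ on
$O\setminus C$. Suppose that its derivative $a$ along the outer normal of
$C$ satisfies $ag>0$ on $\overline\omega$, and put $k=|a/g|^{p-1}$.

Let $\eps_j\downarrow0$. Suppose that
$v_j\in\Wo(\RR^n\setminus(\partial C\setminus\omega))$ converges uniformly
on $O$ to $v_0$, and that for some constant $L$
$$
\Big|\int\Phi(\nabla v_j)\cdot\nabla\phi\,dx
+\eps_j^{1-p}\int_\omega k\,\Phi(v_j)\phi\,dS\Big|\leq L\int|\phi|\,dx
$$
for all $\phi\in\Wo(O\setminus(\partial C\setminus\omega))$. Then
$|v_j/\eps_j-g|\leq3\gamma$ almost everywhere on $\partial C$ for large
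$j$.
\end{lemma}

\begin{proof}
On $\partial C\setminus\omega$ we have $v_j=0$ and $|g|\leq\gamma$. Let
$x_0\in\overline\omega$ and $\beta=g(x_0)+2\gamma$. We show that
$v_j\leq\eps_j\beta$ on $\partial C$ near $x_0$ for large $j$. The upper
bound then follows by compactness, and the lower bound by changing the
signs of $v_j$, $v_0$ and $g$.

Put $a_0=a(x_0)$. Since $k\,\Phi(g)=\Phi(a)$, there is
$\alpha\in(0,|a_0|)$ with
$$
k(x_0)\Phi(\beta)>\Phi(a_0+\alpha)+\Phi(\alpha).
$$
Let $d$ be the signed distance from $\partial C$, positive outside $C$,
and set
$$
\psi_0=a_0d^++\alpha|d|-Md^2 .
$$
On each side of $\partial C$ this function is smooth, with non-zero
gradient near $x_0$. Let $I$ be the jump of
$\Phi(\nabla\psi_0)\cdot\nabla d$ across $\partial C$, that is, the outer
value minus the inner value. Then $I=\Phi(a_0+\alpha)+\Phi(\alpha)$.

Choose $M$ large and then a small ball $Y\Subset O$ about $x_0$, so that
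$\psi_0\geq v_0$ on $\overline Y$ and
\begin{equation}\label{super}
-\Delta_p\psi_0>L\ \text{ on both sides of }\partial C,\qquad
k\,\Phi(\beta)>I\ \text{ on }\overline\omega
\end{equation}
hold uniformly on $\overline Y$. If $x_0\in\omega$ we also require
$\overline Y\cap\partial C\subset\omega$. Let $\chi\geq0$ be smooth, zero
near $x_0$, positive on $\partial Y$, and so small in $C^2$ that
(\ref{super}) also holds for $\psi_0+\chi$ and its jump. Put
$\psi=\eps_j\beta+\psi_0+\chi$.

For large $j$ we have $\psi>v_j$ near $\partial Y$. The function
$\phi=(v_j-\psi)^+1_Y$ is then an allowed test function. This is clear if
$x_0\in\omega$. Otherwise $|g(x_0)|=\gamma$, so $\beta>0$ and
$0\leq\phi\leq|v_j|$ near $\partial C$. As $\psi\geq\eps_j\beta$ on
$\partial C$, integration by parts and (\ref{super}) give
$$
\int\Phi(\nabla\psi)\cdot\nabla\phi\,dx
+\eps_j^{1-p}\int_\omega k\,\Phi(\psi)\phi\,dS\geq L\int\phi\,dx .
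$$
Subtracting this from the inequality for $v_j$ and using the strict
monotonicity of $\Phi$, we get $\phi=0$. Thus $v_j\leq\psi$ in $Y$, and
$\psi=\eps_j\beta$ on $\partial C$ near $x_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{surgery}]
By Lemma \ref{holes} it is enough to find a configuration with the
required wells which agrees with $(\Omega,0)$ outside a compact subset of
$B_s\setminus\{0\}$.

\emph{Step 1: choice of scale.}
The minimizers of the $U_i$ form a compact set in $C^1$ on
$\overline{B^+}$ near $0$. Choose $r$ so small that $\Omega=\Omega_0$ in
$B_{3r}$, that $\lambda_1(B_r)>m(U_i)$ for all $i$, and that all these
minimizers have $\partial_nv>0$ on $\overline{B^+}\cap\overline{B_{2r}}$.
They are then positive in $B^+\cap B_{2r}$.

By Lemmas \ref{stability} and \ref{small} we can decrease $s$ so that
$s<r/4$ and the following holds for \emph{every} configuration agreeing
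with $(\Omega,0)$ outside $B_s$. The $U_i$ are wells, their values are
less than $\lambda_1(B_r)$, and their minimizers are positive on
$B^+\cap\{r/2\leq|x|\leq r\}$.

\emph{Step 2: the tubes.}
Apply Proposition \ref{block} with $\kappa=\lambda_1(B_3)$ to a ball whose
closure lies in $B_s\setminus\overline{\Omega_0}$. Then $\overline C$ and
$-\overline C$ are disjoint. Put $\gamma=\delta/3$, and let $\omega$ and
$d$ be as in Lemma \ref{wall} and its proof. Finitely many components of
$\{x\in\partial C:|g(x)|>\gamma/2\}$ meet $\overline\omega$. Over each of
them take the outer collar $0<d<\tau$, with $\tau$ small. Let $S$ be the
union of these collars.

Join the outer face of each collar by an arc to $\partial B^+$ if $g>0$
below the collar, and to $\partial B^-$ if $g<0$. Apart from their end
points the arcs are to lie in
$$
B_s\setminus\big(\overline{\Omega_0}\cup\pm\{d\leq\tau\}\big).
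$$
Since $n\geq3$ this set is connected, and by general position we can make
the arcs and their negatives pairwise disjoint. Let $T$ be a thin open
neighbourhood of the arcs, and put
$$
\Omega_1=\Omega\cup\pm(C\cup S\cup T).
$$
The set $\Omega_1\cap B_r$ has four components, $C$, $-C$, $P$ and $-P$,
where $P\supset B^+\cap B_r$. The collars over which $g>0$ lie in $P$, and
the others lie in $-P$.

Let $V\geq0$ be any bounded even function with compact support in
$B_s\setminus\{0\}$, and let $v$ be a minimizer of some $U_i$ for
$(\Omega_1,V\,dx)$. By Step 1 the functions $v^-1_P$ and $v1_C$ belong to
$\Wo(\Omega_1\cap B_r)$. Testing (\ref{euler}) with them and using
$m(U_i)<\lambda_1(B_r)$ shows that both vanish. By (R3) we have $v>0$ in
$P$ and $\partial_nv(0)>0$, so all the $U_i$ are positive. By (R2) and
(R3), $v$ is $C^1$ up to $\overline\omega$ from the outside, and its
normal derivative there is non-zero and has the sign of $g$.

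\emph{Step 3: the potential and the wall.}
By Lemma \ref{generic} we can choose $V>0$ on $\pm S$, and $V=0$
elsewhere, so that all minimizers of $U$ have the same absolute value on
$S$. By Step 2 they then coincide on $S$. Let $\lambda_0$ be the value
$m(U)$ for this configuration. Now redefine $V$ on $C$ to be
$\lambda_0-b$, and evenly on $-C$. This is non-negative because
$\lambda_0\geq\lambda_1(B_3)$. The change does not decrease the energy of
any function, and it leaves that of the minimizers of $U$ unchanged. So
$\lambda_0$ and these minimizers stay the same. Denote the energy of
$(\Omega_1,V\,dx)$ by $E_0$.

Let $v_0$ be a minimizer of $U$ for $E_0$. Define $k$ on $\omega$ as in
Lemma \ref{wall}, and extend it evenly to $-\omega$ and by zero elsewhere.
It does not depend on the choice of $v_0$. The set
$\Omega_2=\Omega_1\cup\pm\omega$ is open. Let $E_\eps$ be the energy of
$$
\big(\Omega_2,\;V\,dx+\eps^{1-p}k\,dS\big).
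$$
Then $E_\eps\to E_0$ as $\eps\to0$. Indeed $E_\eps=E_0$ on
$\Wo(\Omega_1)$, and a limit of functions of bounded energy lies in
$\Wo(\Omega_2)$ and has zero trace on $\pm\partial C$, so it lies in
$\Wo(\Omega_1)$. By Lemma \ref{stability} the $U_i$ are positive wells for
$E_\eps$ when $\eps$ is small.

\emph{Step 4: three levels.}
With $\ell(v)=\int_Kv$ define
$$
m_\eps=\min_{\overline U}E_\eps,\qquad
m'_\eps=\min_{\overline U\cap\{\ell\leq\eps t\}}E_\eps,\qquad
m''_\eps=\min_{\overline U\cap\{\ell=\eps t\}}E_\eps .
$$
Take an odd $\psi\in C_c^\infty(\pm C)$ with $\ell(\psi)=t$. The function
$(1-\|\eps\psi\|^p)^{1/p}v_0+\eps\psi$ is a competitor for $m''_\eps$, and
its energy tends to $\lambda_0$. Hence all three numbers tend to
$\lambda_0$. We claim that
\begin{equation}\label{claim}
m_\eps<m'_\eps<m''_\eps\qquad\text{for small }\eps .
\end{equation}

It suffices to prove this along a subsequence of any sequence $\eps\to0$.
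Let $v_\eps$ attain $m'_\eps$ for all $\eps$ in the sequence, or attain
$m''_\eps$ for all of them. By Lemma \ref{stability} we may assume that
$v_\eps$ converges to a minimizer of $U$ for $E_0$, which we again call
$v_0$. In particular $v_\eps\in U$ for small $\eps$.

Variations which vanish on $\pm K$ do not change $\ell$. So $v_\eps$
satisfies (\ref{euler}) for all $\phi\in\Wo(\Omega_2\setminus\pm K)$, with
some Lagrange multiplier $\lambda$. Testing with a fixed
$\phi\in C_c^\infty(S)$ such that $\int\Phi(v_0)\phi\neq0$ shows that
these multipliers are bounded.

By (R1) the $v_\eps$ are uniformly bounded near $\overline\omega$. Since
$v_0$ is continuous there and vanishes on $\partial C$, (R1) also shows
that $\limsup_\eps\sup|v_\eps|$ is arbitrarily small on small balls
centred on that part of $\partial C$. Away from $\partial C$ the
convergence is locally uniform by (R2). Thus $v_\eps\to v_0$ uniformly in
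a neighbourhood of $\overline\omega$, and Lemma \ref{wall} applies. It
shows that $z=\eps^{-1}v_\eps|_C$ satisfies $|z-g|\leq\delta$ on
$\partial C$. Moreover $\ell(z)\leq t$, with equality if $v_\eps$ was
chosen to attain $m''_\eps$.

Take $z'$ from Proposition \ref{block}. Let $v'$ be the odd function equal
to $\eps z'$ on $C$ and to $v_\eps$ outside $\pm C$, and write
$e=E_\eps(v_\eps)$. The two functions have the same trace on the wall, and
$V=\lambda_0-b$ on $C$. Therefore
$$
E_\eps(v')-e\,\|v'\|^p
=2\eps^p\Big(G(z')-G(z)+(\lambda_0-e)\big(\|z'\|^p-\|z\|^p\big)\Big).
$$
By (\ref{gain}) and $e\to\lambda_0$ this is negative for small $\eps$.
Also $v'\to v_0$ in $L^p$. So $v'/\|v'\|$ lies in $U$ and has energy less
than $e$. This proves $m_\eps<m'_\eps$. If $v_\eps$ was chosen to attain
$m''_\eps$, then $\ell(v')\leq\eps(t-\delta)$. Since $\|v'\|\to1$ we get
$\ell(v'/\|v'\|)<\eps t$, which proves $m'_\eps<m''_\eps$.

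\emph{Step 5: the new well.}
Put $U'=U\cap\{\ell<\eps t\}$. Its boundary is contained in the union of
$\partial U$ and $\overline U\cap\{\ell=\eps t\}$. By (\ref{claim}) and
Lemma \ref{stability}, for small $\eps$ the infimum of $E_\eps$ over this
union exceeds $m'_\eps$. So $U'$ is a well for $E_\eps$ with
$m(U')=m'_\eps$. As $\eps\to0$ its minimizers subconverge to minimizers of
$U$ for $E_0$, in $C^1$ on $\overline{B^+}$ near the origin. Hence $U'$ is
positive for small $\eps$. Finally $m'_\eps-m_\eps$ is positive and tends
to zero, so we can fix $\eps$ with $0<m(U')-m(U)<\eta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

It remains to repeat the surgery and pass to the limit.

\medskip
\noindent{\bf Theorem~\ref{main}.}
{\em Let $n\geq 3$ and $1<p\leq n$, $p\neq 2$. There is a bounded
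connected open set $\Omega\subset\RR^n$, whose boundary is smooth away
from one point, such that $\spec_p(\Omega)$ contains a Cantor set.}

\begin{proof}
Start with $\Omega^1=\Omega_0$ and $U_1=\{v\in X:\int_{B^+}v>0\}$. The
first eigenvalue of a ball is simple \cite{lindqvist90}. So the energy has
exactly two global minimizers in $X$, the odd extensions of the suitably
normalized positive and negative first eigenfunctions of $B^+$. Hence
$U_1$ is a well, and it is positive by (R3).

Choose a sequence of integers $i(l)$ with $1\leq i(l)\leq l$ which takes
every positive integer value infinitely often. Suppose we have an
admissible set $\Omega^j$ with positive wells $U_1,\dots,U_j$ such that
\begin{equation}\label{gaps}
0<m(U_{l+1})-m(U_{i(l)})<1/l
\end{equation}
for all $l<j$. By Lemmas \ref{stability} and \ref{small} there is
$s_j<1/j$, smaller than the radii chosen before, such that $U_1,\dots,U_j$
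remain wells and satisfy these inequalities for every configuration
agreeing with $(\Omega^j,0)$ outside $B_{s_j}$. Apply Proposition
\ref{surgery} with $U=U_{i(j)}$, $s=s_j$ and $\eta=1/j$. This gives
$\Omega^{j+1}$ and $U_{j+1}$, and (\ref{gaps}) now holds for $l\leq j$.

Let $\Omega^\infty\subset B_3\setminus\{0\}$ be the set which agrees with
$\Omega^j$ outside $B_{s_j}$ for every $j$. It is open and symmetric, and
its boundary is smooth away from the origin. By the choice of the $s_j$,
all the $U_j$ are wells for $(\Omega^\infty,0)$ and (\ref{gaps}) holds for
all $l$. The numbers $m(U_j)$ therefore form a subset of
$\spec_p(\Omega^\infty)$ without isolated points.

The spectrum of a bounded open set is closed. Indeed, if a sequence of
eigenvalues converges, then a subsequence of normalized eigenfunctions
$u_j$ converges weakly in $\Wo$ and strongly in $L^p$ to some $u$. The
equation gives
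$$
\int\big(\Phi(\nabla u_j)-\Phi(\nabla u)\big)\cdot\nabla(u_j-u)\to0 ,
$$
so the convergence is strong in $\Wo$ and $u$ is an eigenfunction. Thus
$\spec_p(\Omega^\infty)$ contains a non-empty perfect set, and is
uncountable.

An eigenfunction restricts to an eigenfunction on each component where it
does not vanish identically, and there are only countably many components.
So some component $\Omega$ of $\Omega^\infty$ has uncountable spectrum.
Being closed and uncountable, $\spec_p(\Omega)$ contains a Cantor set.
\end{proof}

Since $\spec_p(\rho\Omega)=\rho^{-p}\spec_p(\Omega)$, the Cantor set can be
made to contain any prescribed positive number.

Theorem \ref{main} leaves some cases undecided.

\begin{question}
Can the spectrum fail to be discrete when $n=2$, when $p>n$, or when the
boundary of the domain is smooth everywhere?
\end{question}

Each case meets a different obstacle in our construction. In the plane the
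tubes would have to cross. For $p>n$ the function $y$ in Lemma
\ref{twosides} is bounded, and a point is no longer negligible in Lemma
\ref{small}. The singular boundary point arises because the blocks must
accumulate somewhere.

\end{document}
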